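\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[a4paper,left=3cm,textwidth=15cm]{geometry}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\mathrm{Var}\,}
\newcommand{\Ent}{\mathrm{Ent}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Arg}{\mathrm{Arg}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\newcommand{\proof}{\noindent \textbf{Proof. \quad}}
\newcommand{\remark}{\paragraph{Remark}}
\newcommand{\qed}{\begin{flushright}\nopagebreak[4]$\square$\end{flushright}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}

\title{Entropy inequalities and concentration of measure for all
eigenvalues of random matrices}
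\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every eigenvalue of a Hermitian random matrix with
independent, uniformly bounded entries has subgaussian deviations,
with a constant that depends neither on the size of the matrix nor on
the index of the eigenvalue. This confirms a conjecture of Alon,
Krivelevich and Vu. The proof follows the entropy method for convex
functions, with a determinant identity in place of convexity. As an
application we characterize the laws of the entries, bounded or not,
for which such an estimate holds.
\end{abstract}

\section{Introduction}

We study the fluctuations of single eigenvalues of random matrices
whose entries are independent and otherwise have no structure. Two
definitions will be used throughout.

\begin{defi}
An integrable real random variable $Z$ is \emph{$K$-concentrated} if
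\[
\p(|Z-\E Z|\ge t)\le 2e^{-t^2/K}\qquad\mbox{for all } t\ge0 .
\]
\end{defi}

As is well known, it suffices to check such a bound around any
centre, with any fixed factor in place of $2$, and only for $t$
exceeding a fixed multiple of $\sqrt K$. These changes cost a
constant factor in $K$.

\begin{defi}
A Hermitian $n\times n$ random matrix $X$ is \emph{admissible} if the
entries $X_{ij}$, $i\le j$, are independent and each of them takes
values in a deterministic set of diameter at most $1$.
\end{defi}

The means are arbitrary, the laws may vary from entry to entry, and
some entries may be constant. We write
$\lambda_1(X)\ge\ldots\ge\lambda_n(X)$ for the eigenvalues. The
letter $C$ stands for universal constants, whose values may change
between occurrences.

The largest eigenvalue is a convex Lipschitz function of the entries,
so for admissible $X$ it is $C$-concentrated by Talagrand's
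inequality \cite{T95}. The same holds for the smallest one. The
remaining eigenvalues are neither convex nor concave. Alon,
Krivelevich and Vu \cite{AKV} proved, for real symmetric matrices
with entries bounded by $1$, that $\lambda_s$ is $Cs^2$-concentrated.
They conjectured that the dependence on $s$ comes only from the
proof, and that every eigenvalue obeys a bound like that for
$\lambda_1$. Meckes \cite{Me} wrote $\lambda_s$ as a difference of
two convex functions and improved the constant to $C\min(s,n+1-s)$.
We know of no better estimate in this generality. In the middle of
the spectrum it allows deviations of order $\sqrt n$, which is the
trivial bound coming from the norm of $X-\E X$.

More is known under further assumptions. If the entries satisfy the
logarithmic Sobolev inequality for all smooth functions, then the
Lipschitz property of $\lambda_s$ gives the conjectured bound. For
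discrete entries this property is not enough: the function
$(\sum_j x_j)_+^{1/2}$ is $1$-Lipschitz on $\{-1/2,1/2\}^n$ and has
fluctuations of order $n^{1/4}$. For generalized Wigner matrices the
rigidity theorem of Erd\H{o}s, Yau and Yin \cite{EYY} locates the
eigenvalues on a much finer scale, but it requires centred entries
with comparable variances. The general inequalities of Guionnet and
Zeitouni \cite{GZ} and of Brailovskaya and van Handel \cite{BvH}
concern, respectively, the empirical spectral measure and the
spectrum as a set.

Our starting point is the proof of the logarithmic Sobolev inequality
for convex functions, given by Ledoux \cite{L} for bounded variables
and extended by Adamczak \cite{A} to variables with regular tails.
For a positive random variable $Z$ put
$\Ent Z=\E Z\log Z-\E Z\log\E Z$. Tensorization of entropy and
Jensen's inequality give

\begin{theorem}[see \cite{L}, \cite{A}, \cite{BLM}]\label{thm_ent}
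Let $X=(X_\alpha)$ be a finite family of independent random
variables, and let $X^\alpha$ be obtained from $X$ by replacing
$X_\alpha$ with an independent copy. Then for every bounded
measurable function $\psi$,
\[
\Ent e^{\psi(X)}\le\sum_\alpha
\E\big(\psi(X)-\psi(X^\alpha)\big)_+
\big(e^{\psi(X)}-e^{\psi(X^\alpha)}\big).
\]
\end{theorem}

The increments on the right involve the derivative of $\psi$ along a
segment on which the law may have no mass. In \cite{L} and \cite{A}
convexity is used to replace it by derivatives at points which the
random vector does visit. We will make the same replacement for
smooth spectral statistics. It is possible because, when two
Hermitian matrices differ in one entry and its conjugate, the ratio
of their characteristic polynomials is determined by the
corresponding entries of their two resolvents, see (\ref{det}).

In Section \ref{sec_moments} we prove two moment inequalities for
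functions whose increments are controlled at the endpoints. In
Section \ref{sec_eig} we use them to prove the conjecture: all
eigenvalues of all admissible matrices are $C$-concentrated (Theorem
\ref{thm_main}). In Section \ref{sec_app} we pass to unbounded
entries and obtain a necessary and sufficient condition on their law.

\section{Moment inequalities for functions with increments controlled
at the endpoints}\label{sec_moments}

Let $\cA$ be a finite set and $\Omega=\prod_{\alpha\in\cA}\Omega_\alpha$
a product of measurable spaces. We write $x\sim_\alpha y$ if
$x,y\in\Omega$ agree outside the coordinate $\alpha$. Let $X$ be a
random point of $\Omega$ with independent coordinates and $X'$ an
independent copy of $X$. On functions of $(X,X')$ let $T_\alpha$ be
the operator which exchanges $X_\alpha$ and $X'_\alpha$, and let
$\nabla_\alpha=I-T_\alpha$. Thus $T_\alpha$ preserves expectations and
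$\nabla_\alpha F=F(X)-F(X^\alpha)$ for $F=F(X)$. In this section all
functions on $\Omega$ given in the hypotheses are bounded and
measurable. For a finite family $a=(a_\alpha)$ of functions we put
$|a|^2=\sum_\alpha a_\alpha^2$.

For a convex function an increment is bounded by the derivative at
the endpoint with the larger value. The first theorem allows us to
use either endpoint, at least for small increments.

\begin{theorem}\label{thm_endpoints}
Let $F\colon\Omega\to\R$, $a_\alpha\colon\Omega\to\R_+$ and
$\tau_1,\tau_2>0$. Assume that, whenever $x\sim_\alpha y$,
\begin{equation}\label{hyp1}
|F(x)-F(y)|\le\min\big\{a_\alpha(x)+a_\alpha(y),\;
a_\alpha(x)+\tau_2,\;\tau_1\big\}.
\end{equation}
Then for all $p\ge2$,
\[
\|F-\E F\|_p\le C\big(\sqrt p\,\big\||a|\big\|_p+\tau_1+p\tau_2\big).
\]
\end{theorem}

\proof Put $Z=\tau_1+p\tau_2+|F-\E F|$ and $Z^\alpha=T_\alpha Z$, and
let $2\le q\le p$. Since $|Z-Z^\alpha|\le|\nabla_\alpha F|\le\tau_1$,
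we have $Z\le 2Z^\alpha$. Theorem \ref{thm_ent} with $\psi=q\log Z$
therefore gives
\[
\Ent Z^q\le 2q^2\sum_\alpha\E(\nabla_\alpha F)^2Z^{q-2}.
\]
If $|\nabla_\alpha F|>2a_\alpha(X)$, then (\ref{hyp1}) implies both
$|\nabla_\alpha F|\le2a_\alpha(X^\alpha)$ and
$|\nabla_\alpha F|\le2\tau_2$. The latter bound yields
$Z\le(1+2/p)Z^\alpha$. Hence in every case
\[
(\nabla_\alpha F)^2Z^{q-2}\le 4a_\alpha(X)^2Z^{q-2}
+4e^2a_\alpha(X^\alpha)^2(Z^\alpha)^{q-2}.
\]
Taking expectations and using H\"older's inequality we get
\[
\Ent Z^q\le Cq^2\,\E|a|^2Z^{q-2}
\le Cq^2\big\||a|\big\|_p^2\,\|Z\|_q^{q-2}.
\]
We now differentiate the moments, as in Aida and Stroock \cite{AS}:
\[
\frac{d}{dq}\|Z\|_q^2=\frac{2\,\Ent Z^q}{q^2\|Z\|_q^{q-2}}
\le C\big\||a|\big\|_p^2 .
\]
By the Efron--Stein inequality,
$\Var F\le\frac12\sum_\alpha\E(\nabla_\alpha F)^2\le2\E|a|^2$, so
$\|Z\|_2\le\tau_1+p\tau_2+\sqrt2\,\||a|\|_p$. It remains to integrate
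over $q\in[2,p]$. \qed

Near the ends of a spectral window, (\ref{hyp1}) will fail for some
entries. For each fixed matrix these entries form a graph of bounded
degree, and the next theorem covers this situation. From now on $\cA$
is the family of all sets $\{i,j\}$, $1\le i\le j\le n$.

\begin{theorem}\label{thm_graph}
Let $F\colon\Omega\to\R$, let $a_\alpha$ $(\alpha\in\cA)$ and $b_v$
$(1\le v\le n)$ be nonnegative functions on $\Omega$, and let
$D\ge1$. For $x\in\Omega$ let $\cR(x)\subseteq\cA$ be a set,
depending measurably on $x$, such that every $v$ belongs to at most
$D$ elements of $\cR(x)$. Assume that, whenever $x\sim_\alpha y$,
\begin{equation}\label{hyp2}
|F(x)-F(y)|\le
\begin{cases}
a_\alpha(x)+a_\alpha(y)&\mbox{if }\alpha\notin\cR(x)\cup\cR(y),\\
\sum_{v\in\alpha}\big(b_v(x)+b_v(y)\big)&\mbox{otherwise.}
\end{cases}
\end{equation}
Then
\begin{equation}\label{var}
\Var F\le 4\E|a|^2+24D\,\E|b|^2 .
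\end{equation}
If in addition $|F(x)-F(y)|\le\tau$ whenever $x\sim_\alpha y$, then
for all $p\ge2$,
\begin{equation}\label{mom}
\|F-\E F\|_p\le Cp^{3/2}\big\|\tau^2+|a|^2+D|b|^2\big\|_{p/2}^{1/2}.
\end{equation}
\end{theorem}

\proof Let $\E_\alpha$ denote integration with respect to $X_\alpha$.
The operators $\Pi_\alpha=I-\E_\alpha$ are commuting orthogonal
projections on the space of square integrable functions of $X$. Their
sum $L$ has spectrum in $\{0,1,2,\ldots\}$ and its kernel consists of
the constants. So there is $u$ with $Lu=F-\E F$, and
\begin{equation}\label{bochner}
\begin{split}
\Var F=\|Lu\|_2^2&=\sum_\alpha\|\Pi_\alpha u\|_2^2
+\sum_{\alpha\ne\beta}\|\Pi_\alpha\Pi_\beta u\|_2^2\\
&=\frac12\sum_\alpha\E(\nabla_\alpha u)^2
+\frac14\sum_{\alpha\ne\beta}\E(\nabla_\beta\nabla_\alpha u)^2 .
\end{split}
\end{equation}
On the other hand,
$\Var F=\E FLu=\frac12\sum_\alpha\E\nabla_\alpha F\,\nabla_\alpha u$.
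Let $\chi_\alpha=\ind_{\{\alpha\in\cR(X)\}}$ and
$\rho_\alpha=\max(\chi_\alpha,T_\alpha\chi_\alpha)$. Both
$\rho_\alpha$ and $|\nabla_\alpha u|$ are invariant under $T_\alpha$,
so (\ref{hyp2}) gives
\begin{equation}\label{dual}
\Var F\le\sum_\alpha\E a_\alpha(X)|\nabla_\alpha u|
+\sum_v\E b_v(X)S_v,\qquad
S_v=\sum_{\alpha\ni v}\rho_\alpha|\nabla_\alpha u| .
\end{equation}
By the Cauchy--Schwarz inequality,
$S_v^2\le\sum_{\alpha\ni v}\sum_{\beta\ni v}\rho_\beta(\nabla_\alpha u)^2$.
For $\beta\ne\alpha$ we have
\[
\E(T_\beta\chi_\beta)(\nabla_\alpha u)^2
=\E\chi_\beta(\nabla_\alpha u-\nabla_\beta\nabla_\alpha u)^2
\le2\E\chi_\beta(\nabla_\alpha u)^2+2\E(\nabla_\beta\nabla_\alpha u)^2,
\]
while for $\beta=\alpha$ the left-hand side equals
$\E\chi_\alpha(\nabla_\alpha u)^2$. Thus
\[
\E\rho_\beta(\nabla_\alpha u)^2\le3\E\chi_\beta(\nabla_\alpha u)^2
+2\cdot\ind_{\{\beta\ne\alpha\}}\E(\nabla_\beta\nabla_\alpha u)^2 .
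\]
Now $\sum_{\beta\ni v}\chi_\beta\le D$, each $\alpha$ has at most two
elements, and distinct $\alpha,\beta$ have at most one in common.
Therefore, by (\ref{bochner}),
\[
\sum_v\E S_v^2\le6D\sum_\alpha\E(\nabla_\alpha u)^2
+2\sum_{\alpha\ne\beta}\E(\nabla_\beta\nabla_\alpha u)^2\le12D\,\Var F .
\]
Applying the Cauchy--Schwarz inequality in (\ref{dual}), we obtain
\[
\Var F\le\Big(\sqrt{2\E|a|^2}+\sqrt{12D\,\E|b|^2}\Big)\sqrt{\Var F},
\]
which implies (\ref{var}).

To prove (\ref{mom}), order $\cA$ arbitrarily and let $\cF_k$ be
generated by the first $k$ coordinates. Put
$m_k=\E(F|\cF_k)-\E(F|\cF_{k-1})$, $Q_k=\sum_{l\le k}m_l^2$,
$Q=Q_{\#\cA}$ and $Y=\tau^2+4|a|^2+24D|b|^2$. The hypotheses do not
involve the law of $X$, so (\ref{var}) also holds conditionally on
$\cF_k$. As $|m_k|\le\tau$, we get
\[
\E(Q-Q_{k-1}|\cF_k)=m_k^2+\Var(F|\cF_k)\le\E(Y|\cF_k).
\]
We use Garsia's argument \cite{Ga}. For $q>1$, summation by parts
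gives
\[
Q^q\le q\sum_kQ_k^{q-1}(Q_k-Q_{k-1})
=q\sum_k(Q-Q_{k-1})(Q_k^{q-1}-Q_{k-1}^{q-1}).
\]
Hence $\E Q^q\le q\,\E YQ^{q-1}$ and $\|Q\|_q\le q\|Y\|_q$. For $q=1$
the last bound follows from (\ref{var}). Take $q=p/2$ and apply
Burkholder's inequality \cite{Bu}, which states that
$\|\sum_km_k\|_p\le(p-1)\|Q^{1/2}\|_p$ for martingale differences
and $p\ge2$. \qed

\remark The number of $\alpha\ni v$ with $\alpha\in\cR(X^\alpha)$
need not be bounded, which is why we could not simply use the
Efron--Stein inequality. Solving $Lu=F-\E F$ in order to exploit the
second derivatives of $u$ is a familiar device in the study of
log-concave measures, see e.g.\ \cite{Kl}.

\section{Concentration for spectral statistics and eigenvalues}
\label{sec_eig}

Here is our main result.

\begin{theorem}\label{thm_main}
There is a universal constant $C$ such that for every $n$, every
admissible $n\times n$ matrix $X$, every $1\le s\le n$ and all
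$t\ge0$,
\[
\p\big(|\lambda_s(X)-\E\lambda_s(X)|\ge t\big)\le2e^{-t^2/C}.
\]
\end{theorem}

It will be deduced from an estimate for smoothed counting functions.
Let
\[
\kappa(x)=(1-x^2)_+^6 .
\]

\begin{theorem}\label{thm_stat}
Let $X$ be admissible, $\eta\ge4$ and $\Theta=\tr\kappa(X/\eta)$. If
$f\colon\R\to\R$ is of class $C^3$ and
\begin{equation}\label{decay}
|f^{(l)}(x)|\le(1-|x|)_+^{6-l},\qquad l=1,2,3,\quad x\in\R,
\end{equation}
then for $2\le p\le\eta^2$,
\[
\big\|\tr f(X/\eta)-\E\,\tr f(X/\eta)\big\|_p
\le C\frac{\sqrt p}{\eta}\sqrt{1+\E\Theta}.
\]
\end{theorem}

The function $f$ may take different values at $-1$ and $1$. It is
essential that $\Theta$ counts only the eigenvalues in
$(-\eta,\eta)$, since there may be arbitrarily many just outside this
interval. The proofs of both theorems rest on three deterministic
lemmas.

\subsection{Changing one entry}

For a Hermitian matrix $H$ let $N_H(W)$ be the number of its
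eigenvalues in a set $W$, and let $n_H(x)=N_H((x,\infty))$. We write
$\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{S_1}$ for the operator,
Hilbert--Schmidt and trace norms. We will use the interlacing
inequalities and Lidskii's inequality
\begin{equation}\label{lidskii}
\int_\R|n_{H_1}(x)-n_{H_2}(x)|\,dx
=\sum_s|\lambda_s(H_1)-\lambda_s(H_2)|\le\|H_1-H_2\|_{S_1},
\end{equation}
see \cite[Chapter III]{Bh}.

Throughout this subsection $\alpha=\{i,j\}$, and $H,H'$ are Hermitian
matrices such that
\[
H'-H=V=\delta e_ie_j^*+\bar\delta e_je_i^*,\qquad
|\delta|\le1,\quad\|V\|\le1 .
\]
The case $i=j$ is allowed. Any two values of an admissible matrix
which differ only in the coordinate $\alpha$ are related in this way.

\begin{defi}
Let $J=[c-r,c+r]$, $r>0$. A function $\varphi\colon\R\to\R$ of class
$C^3$ is \emph{adapted} to $J$ if $\varphi'=0$ outside $J$ and
$|\varphi^{(l)}|\le r^{-l}$ for $l=1,2,3$. We put
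\[
3J=[c-3r,c+3r],\qquad J^+=3J+[0,1],\qquad J^-=3J+[-1,0].
\]
\end{defi}

Fix such $J$ and $\varphi$, and let $F(H)=\tr\varphi(H)$. Let
$\xi=n_{H'}-n_H$ be the spectral shift function of Lifshits and Krein
\cite{Kr}. Then
\begin{equation}\label{shift}
F(H')-F(H)=\int_J\varphi'(x)\xi(x)\,dx,\qquad
|\xi|\le1,\qquad\int_\R|\xi|\le2 .
\end{equation}
Indeed, $V$ has at most one positive and at most one negative
eigenvalue, and $\|V\|_{S_1}\le2$.

\begin{lemma}\label{lem_easy}
We have
$|F(H')-F(H)|\le\min\{2,\;2/r,\;2|\varphi'(H)_{ij}|+r^{-2}\}$.
\end{lemma}

\proof The first two bounds follow from (\ref{shift}). Let $(v_k)$
and $(v'_l)$ be orthonormal eigenbases of $H$ and $H'$, with
eigenvalues $\lambda_k$ and $\lambda'_l$. Then
\[
F(H')-F(H)-\tr\varphi'(H)V=\sum_{k,l}
\big(\varphi(\lambda'_l)-\varphi(\lambda_k)
-\varphi'(\lambda_k)(\lambda'_l-\lambda_k)\big)|\langle v_k,v'_l\rangle|^2 .
\]
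By Taylor's formula the modulus of the right-hand side is at most
$\frac12r^{-2}\|V\|_{HS}^2\le r^{-2}$. \qed

We split the resolvent $G(z)=(H-z)^{-1}$ as
$G^{\rm in}(z)+G^{\rm out}(z)$, where the two terms collect the
eigenvalues inside and outside $3J$. The matrix $B=G^{\rm out}(c)$ is
Hermitian, $\|B\|\le1/(3r)$, and
$G^{\rm out}(z)=\sum_{k\ge0}(z-c)^kB^{k+1}$ for $|z-c|<3r$. For
$1\le v,w\le n$ define
\[
\gamma_{vw}(H)=\sum_{k\ge0}(2r)^k\big|(B^{k+1})_{vw}\big|,\qquad
\cR(H)=\big\{\{v,w\}\colon\gamma_{vw}(H)>1/2\big\}.
\]
Thus $\gamma_{vw}=\gamma_{wv}$ bounds $|G^{\rm out}_{vw}(z)|$ on the
disc $|z-c|<2r$. For every $v$,
\[
\Big(\sum_w\gamma_{vw}^2\Big)^{1/2}
\le\sum_{k\ge0}(2r)^k\|B\|^{k+1}\le\frac1r .
\]
Consequently
\begin{equation}\label{degree}
\#\{\beta\in\cR(H)\colon v\in\beta\}\le4r^{-2},\qquad
\mbox{and}\quad\cR(H)=\emptyset\ \mbox{ if } r\ge2 .
\end{equation}

The following lemma is our substitute for convexity.

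\begin{lemma}\label{lem_key}
There are bounded Borel functions $a_\beta\ge0$, $\beta\in\cA$, on
the space of Hermitian matrices, depending only on $J$ and $\varphi$,
such that $|a(H)|^2\le Cr^{-2}N_H(3J)$ for all $H$, and
\[
|F(H')-F(H)|\le a_\alpha(H)+a_\alpha(H')\qquad
\mbox{whenever }\alpha\notin\cR(H)\cup\cR(H').
\]
\end{lemma}

\proof We mark the resolvent of $H'$ and its two parts with a tilde.
Consider the matrix
\[
H+\delta e_ie_j^*=H'-\bar\delta e_je_i^*,
\]
which is in general not Hermitian. It is a rank one perturbation both
of $H$ and of $H'$. Computing its characteristic polynomial in two
ways, we get for $z\notin\R$
\begin{equation}\label{det}
\det(H-z)\big(1+\delta G_{ji}(z)\big)
=\det(H'-z)\big(1-\bar\delta\tilde G_{ij}(z)\big).
\end{equation}
Also, by the definition of $\xi$,
\[
\frac{\det(H'-z)}{\det(H-z)}=\exp\int_\R\frac{\xi(t)}{t-z}\,dt .
\]
Let $\Phi(z)$ be the imaginary part of the last integral. In the
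upper half-plane $\Phi/\pi$ is the Poisson integral of $\xi$, and
$\Phi(\bar z)=-\Phi(z)$. In particular $|\Phi|\le\pi$.

Assume that $\alpha\notin\cR(H)\cup\cR(H')$. On the disc $|z-c|<2r$
both $\delta G^{\rm out}_{ji}$ and $\bar\delta\tilde G^{\rm out}_{ij}$
are analytic and bounded by $1/2$. So, with $\Arg$ denoting the
principal argument, the function
\[
\theta(z)=\Arg\big(1+\delta G^{\rm out}_{ji}(z)\big)
-\Arg\big(1-\bar\delta\tilde G^{\rm out}_{ij}(z)\big)
\]
is harmonic on this disc and $|\theta|\le\pi/3$. We claim that at all
non-real points of the disc,
\begin{equation}\label{arg}
|\Phi(z)-\theta(z)|\le6\pi g(z),\qquad\mbox{where}\quad
g(z)=|G^{\rm in}_{ji}(z)|+|\tilde G^{\rm in}_{ij}(z)| .
\end{equation}
As $|\Phi-\theta|\le4\pi/3$, we may assume that $g(z)\le1/4$. The
numbers
\[
w_1=\frac{\delta G^{\rm in}_{ji}(z)}{1+\delta G^{\rm out}_{ji}(z)},
\qquad
w_2=\frac{\bar\delta\tilde G^{\rm in}_{ij}(z)}
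{1-\bar\delta\tilde G^{\rm out}_{ij}(z)}
\]
then satisfy $|w_1|+|w_2|\le2g(z)\le1/2$, and by (\ref{det})
\[
\Phi(z)-\theta(z)\equiv\Arg(1+w_1)-\Arg(1-w_2)\pmod{2\pi}.
\]
The modulus of the right-hand side is at most
$\frac\pi2(|w_1|+|w_2|)\le\pi g(z)\le\pi/4$. The two sides thus
differ by less than $2\pi$, so they are equal and (\ref{arg})
follows.

On the upper half of the disc consider the bounded harmonic function
\[
u(z)=\frac{(\Phi-\theta)(z)-(\Phi-\theta)(\bar z)}{2\pi}
=\frac{\Phi(z)}{\pi}-\frac{\theta(z)-\theta(\bar z)}{2\pi}.
\]
Since $\theta$ is continuous across the real axis,
$u(x+\iu y)\to\xi(x)$ as $y\downarrow0$, for all but finitely many
$x\in J$. Since $G^{\rm in}(\bar z)=G^{\rm in}(z)^*$, (\ref{arg})
gives
\begin{equation}\label{ubound}
|u(z)|\le\sigma_\alpha(H,z)+\sigma_\alpha(H',z),\qquad
\sigma_\alpha(H,z)=3\big(|G^{\rm in}_{ij}(z)|+|G^{\rm in}_{ji}(z)|\big).
\end{equation}

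For $0<y\le r$ let $h(y)=\int_J\varphi'(x)u(x+\iu y)\,dx$. By
(\ref{shift}), $h(0+)=F(H')-F(H)$. Harmonicity and two integrations
by parts show that $h''(y)=-\int_J\varphi'''(x)u(x+\iu y)\,dx$. In
particular $h''$ is bounded, and Taylor's formula gives
\[
h(0+)=2h(r/2)-h(r)+\int_0^r\min(y,r-y)h''(y)\,dy .
\]
Hence $|F(H')-F(H)|\le\int|u(x+\iu y)|\,d\omega(x,y)$, where $\omega$
is the measure on $J\times(0,r]$ given by
\[
\omega=r^{-1}dx\otimes(2\varepsilon_{r/2}+\varepsilon_r)
+r^{-3}dx\otimes y\,dy
\]
and $\varepsilon_y$ is the unit mass at $y$. In view of
(\ref{ubound}), the required bound on the increment holds with
$a_\alpha(H)=\int\sigma_\alpha(H,x+\iu y)\,d\omega(x,y)$. Finally,
$\|G^{\rm in}(x+\iu y)\|_{HS}\le y^{-1}N_H(3J)^{1/2}$ and
$\int y^{-1}d\omega=12/r$, so Minkowski's inequality gives
$|a(H)|\le72\,r^{-1}N_H(3J)^{1/2}$. \qed

For the remaining entries a cruder bound will do.

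\begin{lemma}\label{lem_crude}
Let $b_v(H)=4r^{-1}|\ind_{J^+}(H)e_v|$. Then
$|b(H)|^2=16r^{-2}N_H(J^+)$ and
\[
|F(H')-F(H)|\le\sum_{v\in\alpha}\big(b_v(H)+b_v(H')\big).
\]
\end{lemma}

\proof The identity is clear. Let $P_1$ and $P_2$ be the spectral
projections of $H$ for $J^+$ and $(c+3r+1,\infty)$, and let
$P=P_1+P_2$. On the range of $P$ consider the operators
\[
H_1=PH'P,\qquad H_2=P_1HP_1+P_2H'P_2 .
\]
As $\|V\|\le1$, all eigenvalues of the second block of $H_2$ exceed
$c+3r$. Hence $n_{H_2}=n_H$ on $J$. By interlacing,
$n_{H'}\ge n_{H_1}$, so $\xi\ge n_{H_1}-n_{H_2}$ on $J$. Moreover
$H_1-H_2=P_1VP+P_2VP_1$. Thus (\ref{lidskii}) yields
\[
\int_J\max(-\xi,0)\,dx\le2\|P_1V\|_{S_1}\le2\big(|P_1e_i|+|P_1e_j|\big)
\le r\sum_{v\in\alpha}b_v(H).
\]
Exchanging $H$ and $H'$ gives the corresponding bound for
$\max(\xi,0)$. We conclude by (\ref{shift}), since
$|\varphi'|\le1/r$. \qed

\subsection{Spectral statistics in a window}

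\begin{prop}\label{prop_piece}
Let $X$ be admissible, let $\varphi$ be adapted to $J=[c-r,c+r]$, and
let $W$ be either of the intervals $J^+,J^-$. Then for $p\ge2$,
\[
\|\tr\varphi(X)-\E\,\tr\varphi(X)\|_p\le C\|1+N_X(W)\|_{p/2}^{1/2}\cdot
\begin{cases}
\sqrt p\,r^{-1}+p\,r^{-2}&\mbox{if } r\ge2,\\
p^{3/2}r^{-2}&\mbox{if } r<2.
\end{cases}
\]
\end{prop}

\proof Passing to $-X$ and $\varphi(-\,\cdot)$ if necessary, we may
assume that $W=J^+$. Let $\Omega_\alpha$ be the set of diameter at
most $1$ in which the entry indexed by $\alpha$ takes values.

If $r\ge2$, then all the sets $\cR(H)$ are empty. By Lemmas
\ref{lem_easy} and \ref{lem_key}, condition (\ref{hyp1}) holds with
$\tau_1=2/r$, $\tau_2=r^{-2}$ and the functions
$a_\alpha(H)+2|\varphi'(H)_{ij}|$. The sum of their squares is at
most $Cr^{-2}N_H(3J)$, because
$\|\varphi'(H)\|_{HS}^2\le r^{-2}N_H(J)$. So Theorem
\ref{thm_endpoints} gives the claim.

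If $r<2$, then by (\ref{degree}) and the three lemmas, Theorem
\ref{thm_graph} applies with $D=4r^{-2}$ and $\tau=2$. In this case
$\tau^2+|a|^2+D|b|^2\le Cr^{-4}(1+N_X(J^+))$. \qed

\paragraph{Proof of Theorem \ref{thm_stat}\quad}
Fix a Whitney partition of unity on $(-1,1)$. It consists of smooth
functions $\chi_k\ge0$ with sum $1$ on $(-1,1)$ and points
$c_k\in(-1,1)$ such that, with $d_k=1-|c_k|$,
\begin{itemize}
\item $\chi_k$ is supported in $[c_k-d_k/6,\,c_k+d_k/6]$ and
$|\chi_k^{(l)}|\le Cd_k^{-l}$ for $l=0,1,2$,
\item for every $d>0$ at most $C$ indices $k$ satisfy $d\le d_k\le2d$.
\end{itemize}
In particular $\sum_{k\colon d_k\le d}d_k\le Cd$.

Let $f_k(x)=\int_{-\infty}^xf'\chi_k$. Then $f=f(-1)+\sum_kf_k$
uniformly on $\R$, and by (\ref{decay}) we have
$|f_k^{(l)}|\le Cd_k^{6-l}$ for $l=1,2,3$. Therefore
$f_k(x/\eta)=Cd_k^6\varphi_k(x)$, where $\varphi_k$ is adapted to the
interval $J_k$ with centre $\eta c_k$ and radius $r_k=\eta d_k/6$.

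We extend these intervals towards the middle of the window: put
$W_k=J_k^+$ if $c_k\le0$ and $W_k=J_k^-$ otherwise. For
$x\in\eta^{-1}W_k$ and $c_k\le0$ we have
$-1+d_k/2\le x\le1/2+1/\eta\le3/4$, and the case $c_k>0$ is
symmetric. So $1-|x|\ge d_k/4$ on $\eta^{-1}W_k$, which gives
\[
1+N_X(W_k)\le Cd_k^{-6}(1+\Theta).
\]
We apply Proposition \ref{prop_piece} to each $\varphi_k$ and sum
over $k$. Since $p\le\eta^2$, we obtain
\begin{align}
&\big\|\tr f(X/\eta)-\E\,\tr f(X/\eta)\big\|_p\nonumber\\
&\qquad\le C\|1+\Theta\|_{p/2}^{1/2}\bigg(
\sum_{d_k\ge12/\eta}\Big(d_k^2\frac{\sqrt p}{\eta}+d_k\frac{p}{\eta^2}\Big)
+\sum_{d_k<12/\eta}d_k\frac{p^{3/2}}{\eta^2}\bigg)\nonumber\\
&\qquad\le C\frac{\sqrt p}{\eta}\|1+\Theta\|_p^{1/2}.\label{self}
\end{align}
A fixed positive multiple of $\kappa$ satisfies (\ref{decay}), so
(\ref{self}) can be applied to $\Theta$ itself. This gives
\[
\|1+\Theta\|_p\le1+\E\Theta+C\|1+\Theta\|_p^{1/2},
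\]
whence $\|1+\Theta\|_p\le C(1+\E\Theta)$. Substituting this in
(\ref{self}) ends the proof. \qed

\subsection{Individual eigenvalues}

\paragraph{Proof of Theorem \ref{thm_main}\quad}
Let $f$ be the distribution function of the probability density
proportional to $(1-x^2)_+^5$. There is a universal
$\varepsilon\in(0,1/2]$ such that $\min(f,1-f)\ge\varepsilon\kappa$ on
$\R$. The functions $f_\pm=f\pm\varepsilon\kappa$ satisfy
(\ref{decay}) up to a universal factor, and
\[
\ind_{[1,\infty)}\le f_-\le f_+\le\ind_{(-1,\infty)} .
\]
Let $\eta\ge4$ and $F_\pm=\tr f_\pm(X/\eta)$. Then
\[
\{\lambda_s(X)\ge\eta\}\subseteq\{F_-\ge s\},\qquad
\{\lambda_s(X)\le-\eta\}\subseteq\{F_+\le s-1\}.
\]
As $F_+-F_-=2\varepsilon\Theta$, we have
\[
(s-\E F_-)+(\E F_+-s+1)=1+2\varepsilon\E\Theta\ge2\varepsilon(1+\E\Theta).
\]
So one of the two terms on the left is at least
$\varepsilon(1+\E\Theta)$. By Chebyshev's inequality and Theorem
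\ref{thm_stat}, one of the events $\{F_-\ge s\}$, $\{F_+\le s-1\}$
has probability at most $(C_0\sqrt p/\eta)^p$, for all
$2\le p\le\eta^2$ and a universal $C_0\ge1$. We take
$p=\eta^2/(eC_0)^2$. The matrix $X-xI$ is admissible for every
$x\in\R$, so we have shown that for all $x\in\R$ and $\eta\ge2eC_0$,
\[
\min\big\{\p(\lambda_s(X)\ge x+\eta),\;\p(\lambda_s(X)\le x-\eta)\big\}
\le e^{-\eta^2/(eC_0)^2}<\frac12 .
\]
Let $M$ be a median of $\lambda_s(X)$. For $x=M+\eta$ the second
probability is at least $1/2$, so the bound applies to the first one.
For $x=M-\eta$ the roles are reversed. Thus
\[
\p(|\lambda_s(X)-M|\ge2\eta)\le2e^{-\eta^2/(eC_0)^2},\qquad\eta\ge2eC_0,
\]
and $\lambda_s(X)$ is $C$-concentrated. \qed

\paragraph{Example} The theorem applies to the adjacency matrix of
any random graph with independent edges, whatever their
probabilities, and to the sum of this matrix and an arbitrary
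deterministic Hermitian matrix.

\medskip

The singular values of a rectangular matrix $Y$ are the largest
eigenvalues of
$\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. This
gives

\begin{cor}
Let $Y$ be a rectangular matrix with independent complex entries,
each taking values in a set of diameter at most $1$. Then every
singular value of $Y$ is $C$-concentrated.
\end{cor}

\remark Apart from the value of $C$, Theorem \ref{thm_main} cannot be
improved for any $s$. Let $S$ be a symmetric $m\times m$ matrix with
independent symmetric $\pm1/2$ entries on and above the diagonal, and
let $v=m^{-1/2}(1,\ldots,1)$. Take for $X$ the direct sum of
$2TI_{s-1}$ and $Tvv^*+S$. As $T\to\infty$, $\lambda_s(X)-T$ tends to
$\langle Sv,v\rangle$. As $m\to\infty$, this variable converges in
law to a Gaussian one with variance $1/2$.

\section{An application to unbounded entries}\label{sec_app}

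Since Theorem \ref{thm_main} is uniform over all admissible matrices,
it can be used conditionally. In this way we remove the assumption of
boundedness. Let $\nu$ be the measure on $\R$ with density
$\frac12e^{-|x|}$, and consider Borel maps $U$ on $\R$ such that
\begin{equation}\label{cond}
|U(x)-U(y)|\le L\sqrt{1+|x-y|},\qquad x,y\in\R .
\end{equation}

\begin{theorem}\label{thm_unb}
Let $X$ be a Hermitian random matrix whose entries $X_\alpha$,
$\alpha\in\cA$, on and above the diagonal are independent. Assume
that the law of $X_\alpha$ is the image of $\nu$ under a map
$U_\alpha$ satisfying (\ref{cond}). Then every eigenvalue
$\lambda_s(X)$ is $CL^2$-concentrated.
\end{theorem}

We will use Talagrand's inequality \cite{T91} in the form given by
Maurey \cite{Ma}. For every Borel set $A\subseteq\R^N$ and $t>0$,
\begin{equation}\label{twolevel}
\nu^N(A)\Big(1-\nu^N\big(A+6\sqrt tB_2^N+9tB_1^N\big)\Big)\le e^{-t},
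\end{equation}
where $B_q^N$ is the unit ball of $\ell_q^N$.

\medskip

\proof We may assume that $L=1$ and
$X_\alpha=U_\alpha(\zeta_\alpha)$, where the variables
$\zeta_\alpha,\zeta'_\alpha$, $\alpha\in\cA$, are independent with law
$\nu$. Put
\[
Y_\alpha=\zeta_\alpha+\mathrm{sgn}(\zeta'_\alpha)
\big(1-e^{-|\zeta'_\alpha|/3}\big).
\]
The second summand has density $\frac32(1-|x|)_+^2$. Given $Y=y$, the
variables $\zeta_\alpha$ are therefore independent, with densities
$g_{y_\alpha}^2/\|g_{y_\alpha}\|_{L^2}^2$, where
\[
g_w(x)=e^{-|x|/2}(1-|w-x|)_+ .
\]
Let $\p_y$ be this conditional law and $m(y)$ the mean of
$\lambda_s(X)$ under $\p_y$. Under $\p_y$ we have
$|\zeta_\alpha-y_\alpha|\le1$, so $X/\sqrt3$ is admissible and
\begin{equation}\label{condconc}
\p_y(|\lambda_s(X)-m(y)|\ge t)\le2e^{-t^2/C},\qquad t\ge0 .
\end{equation}
It is thus enough to prove that $m(Y)$ is $C$-concentrated. For a
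vector $w$ let $\ell(w)=\sum_k\min(w_k^2,|w_k|)$. We claim that
\begin{equation}\label{coarse}
|m(y)-m(y')|\le C\big(1+\sqrt{\ell(y-y')}\big).
\end{equation}

For real $w,w'$ with $|w-w'|\le1$ we have
$\|g_w-g_{w'}\|_{L^2}\le Ce^{-|w|/2}|w-w'|$ and
$\|g_w\|_{L^2}\ge e^{-|w|/2}/C$. After normalization in $L^2$ the two
functions are therefore at distance at most $C|w-w'|$. So there is a
universal $\varepsilon\in(0,1)$ such that, for $|w-w'|\le\varepsilon$,
the scalar product of the normalized functions is at least
$e^{-C(w-w')^2}$. By changing the coordinates in two groups, it
suffices to prove (\ref{coarse}) in the following two cases.

\paragraph{(i)} $|y_\alpha-y'_\alpha|\le\varepsilon$ for all $\alpha$.
Let $t=|m(y)-m(y')|/2$ and $A=\{|\lambda_s(X)-m(y)|<t\}$. On $A$ we
have $|\lambda_s(X)-m(y')|\ge t$. By the Cauchy--Schwarz inequality
and (\ref{condconc}),
\[
e^{-C\ell(y-y')}\le\int\sqrt{d\p_y\,d\p_{y'}}
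\le\sqrt{\p_y(A^c)}+\sqrt{\p_{y'}(A)}\le2\sqrt2\,e^{-t^2/(2C)},
\]
which gives (\ref{coarse}).

\paragraph{(ii)} For each $\alpha$, either $y_\alpha=y'_\alpha$ or
$|y_\alpha-y'_\alpha|>\varepsilon$. Couple $\p_y$ and $\p_{y'}$ so
that the coordinates of the first kind agree. By (\ref{cond}), the
entries of the second kind differ by at most
$(3+|y_\alpha-y'_\alpha|)^{1/2}$. The two matrices are then at
Hilbert--Schmidt distance at most $C\sqrt{\ell(y-y')}$, and
(\ref{coarse}) follows from Weyl's inequality.

\medskip

Each $Y_\alpha$ is $1$-Lipschitz in $\zeta_\alpha$ and in
$\zeta'_\alpha$, and $\ell(w+w')\le4\ell(w)+4\ell(w')$. Hence
(\ref{coarse}) also holds for $m(Y)$ regarded as a function of
$(\zeta,\zeta')\in\R^N$, $N=2\#\cA$. Moreover $\ell\le Ct$ on
$6\sqrt tB_2^N+9tB_1^N$. Let $M$ be a median of $m(Y)$. Applying
(\ref{twolevel}) to the sets $\{m(Y)\le M\}$ and $\{m(Y)\ge M\}$, we
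get $\p(|m(Y)-M|>C(1+\sqrt t))\le4e^{-t}$ for all $t>0$. \qed

The condition (\ref{cond}) cannot be weakened.

\begin{cor}\label{cor_char}
Let $\mu$ be a probability measure on $\R$ and let $U$ be a
non-decreasing map transporting $\nu$ onto $\mu$. The following are
equivalent:
\begin{itemize}
\item[(i)] $U$ satisfies (\ref{cond}) for some $L$,
\item[(ii)] for some $K$, all eigenvalues of $X$ are
$K$-concentrated whenever $X$ is a real symmetric matrix, of any
size, whose entries on and above the diagonal are independent and
each is either constant or has law $\mu$.
\end{itemize}
The optimal values of $K$ and $L^2$ are comparable up to universal
factors.
\end{cor}

\proof By Theorem \ref{thm_unb}, (i) implies (ii). For the converse
fix $x,h\ge0$ and let $n=\lceil e^x\rceil$. Consider the diagonal
matrix with entries $U(\zeta_1),\ldots,U(\zeta_n)$, where the
$\zeta_i$ are independent with law $\nu$. Then
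$\lambda_1=U(\max_i\zeta_i)$, so
\begin{align*}
\p(\lambda_1\le U(x))&\ge(1-e^{-x}/2)^n\ge1/4,\\
\p(\lambda_1\ge U(x+h))&\ge1-(1-e^{-x-h}/2)^n\ge e^{-h}/4 .
\end{align*}
By (ii), $U(x)\ge\E\lambda_1-\sqrt{K\log8}$ and
$U(x+h)\le\E\lambda_1+\sqrt{K(h+\log8)}$. This proves (\ref{cond}) on
$[0,\infty)$ with $L=C\sqrt K$. The same argument with $\lambda_n$
covers $(-\infty,0]$, and the triangle inequality gives (i). \qed

\remark Shu and Strzelecki \cite{SS} proved that, for measures with
all exponential moments finite, condition (i) is equivalent to the
logarithmic Sobolev inequality for convex functions. That inequality
thus characterizes dimension-free subgaussian concentration of all
eigenvalues, although only the largest one is convex. In particular
Theorem \ref{thm_unb} covers entries with laws in the class
$\mathcal{M}(m,\sigma^2)$ of \cite{A}.

\end{document}
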